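\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bq}{\bm{q}}
\newcommand{\bg}{\bm{g}}
\newcommand{\be}{\bm{e}}
\newcommand{\bal}{{\bm\alpha}}
\newcommand{\bnu}{{\bm\nu}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gap}{\mathfrak{g}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
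\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal rate of normal fluctuation in quantum ergodicity for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eigenvector overlap, Berry--Esseen bound, Stein's method, cumulant expansion}

\begin{document}

\begin{abstract}
We prove a Berry--Esseen bound for the quadratic form of a deterministic matrix on an arbitrary eigenvector of an $N\times N$ Wigner matrix. The error is the Lyapunov ratio of the observable plus $N^{-1/2+\epsilon}$, and the exponent is optimal. We also identify, at the same rate, the joint law of the overlaps of finitely many eigenvectors with observables of any rank. The results hold in the entire spectrum and allow discrete entries. The proof uses Stein's method in place of the Dyson Brownian motion.
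\end{abstract}

\maketitle

\section{Introduction}

The eigenvectors of a chaotic quantum system are expected to spread evenly over phase space. This property is known as quantum unique ergodicity (QUE) or eigenstate thermalisation. For the eigenvectors $\bu_1,\dots,\bu_N$ of a Wigner matrix it holds in a strong form~\cite{CES1,CES3,CEH}: for every deterministic $A$, with very high probability,
\[
\max_{i,j}\big|\br{\bu_i,A\bu_j}-\delta_{ij}\br{A}\big|\le N^{-1+\epsilon}\hs{\mathring A},\qquad \br A:=\tfrac1N\Tr A,\quad \mathring A:=A-\br A .
\]
The next question concerns the law of the normalised overlap
\begin{equation}\label{eq:X}
\cX_i:=\sqrt{\frac{\beta N}{2\br{\mathring A^2}}}\,\big[\br{\bu_i,A\bu_i}-\br A\big],\qquad A=A^*,
\end{equation}
where $\beta=1$ in the real case and $\beta=2$ in the complex case. Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES2} proved that the moments of $\cX_i$ converge to those of a standard Gaussian, with a small polynomial rate. They assumed that $i$ is a bulk index and that $A$ has high rank, in the sense that $\|A\|\lesssim1\lesssim\br{\mathring A^2}$.

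We remove both restrictions and obtain the optimal rate. Theorem~\ref{thm:BE} states that, for every $i$ and $A$, the Kolmogorov distance from $\cX_i$ to the normal law is at most
\[
C\Big(\frac{\Tr|\mathring A|^3}{\hs{\mathring A}^3}+N^{-1/2+\epsilon}\Big).
\]
It also shows that $\cX_i$ is asymptotically normal if and only if $\|\mathring A\|/\hs{\mathring A}\to0$. Theorem~\ref{thm:joint} gives the joint law of finitely many diagonal and off-diagonal overlaps, whether Gaussian or not, with error $N^{-1/2+\epsilon}$.

\subsection{Earlier results on overlaps}
Bourgade and Yau~\cite{BY} introduced the eigenvector moment flow and proved that the projections $\sqrt N\br{\bq,\bu_i}$ are asymptotically Gaussian. Marcinek and Yau~\cite{MY} found their joint law in the bulk. At the same time as~\cite{CES2}, Benigni and Lopatto~\cite{BL22} proved the normality of~\eqref{eq:X} throughout the spectrum when $A$ is a projection of rank between $N^\tau$ and $N^{1-\tau}$.

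For general observables with $\hs{\mathring A}\ge N^{\tau}\|\mathring A\|$, normality was proved in the bulk in~\cite{CES3}, and at the edge in~\cite{BCLX} and~\cite{HHW}. Joint fluctuations of diagonal and off-diagonal overlaps in the bulk were obtained in~\cite{BC}. These theorems do not cover general observables between the bulk and the edge, or an effective rank that diverges slowly. None of them gives the optimal rate.

\subsection{Speed of convergence}
The closest quantitative result is due to Benigni and Lopatto~\cite{BL26}. For generalized Wigner matrices they prove joint normality of the projections $\sqrt N\br{\bq,\bu_i}$ in the entire spectrum. When the entries have a \emph{smooth density}, they obtain the optimal rate $N^{-1/2+\epsilon}$ in Kolmogorov distance. They can then also treat a growing number of projections, though not as many as a high rank observable requires. Smoothness is used to remove the Gaussian component that the dynamics adds to the matrix. For eigenvalue gaps, Zhang~\cite{Zha} reached the rate $N^{-1/2+\epsilon}$ for atomic entry laws supported on sufficiently many points. Our theorems need no regularity of the entries and apply, for instance, to random sign matrices.

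\subsection{Main ideas of the proof}
There are three steps.
\begin{enumerate}[label=Step \arabic*.,leftmargin=*]
\item The matrix field $U=(\lambda_i-H)\by\bu_i^*+\bu_i\by^*(\lambda_i-H)$ is an infinitesimal rotation of $H$, so $\Tr HU=0$. We expand $\E\Tr WU$ in cumulants. The factor $\lambda_i-H$ cancels the small denominators in the second order term, which becomes the Gaussian Stein operator for $\sqrt N\bu_i$. Terms of order four and higher are formally $O(N^{-1/2})$. So is the third order term, by a parity argument.
\item The higher order terms contain derivatives of eigenvectors, which are large when a gap is small. We can only afford to discard gaps below $N^{-3/2+\epsilon}$. We therefore split each derivative into two parts. One part leaves the eigenvalues near $\lambda_i$ fixed and is harmless. The other is spread evenly over all matrix entries and can be integrated by parts, even for discrete entries. Iterating removes all singularities from the expectations (Proposition~\ref{prop:remove}).
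\item A second integration by parts, along a rotation that mixes $\bu_i$ with its neighbours, controls the characteristic function at high frequencies. This gives the Berry--Esseen bound.
\end{enumerate}

Several ingredients come from earlier work. He, Huang and Wang~\cite{HHW} computed the law of \emph{edge} eigenvectors directly by cumulant expansion, working with Green functions. A related approach to eigenvalues is~\cite{BH}. Gains from an index that occurs an odd number of times are used in~\cite{SX,HHW}. The generator form of Stein's method is from~\cite{Bar}, and infinitesimal rotations were used for Haar matrices in~\cite{Mec}. Steps 2 and 3 are in the spirit of Malliavin calculus. Our bound on small gaps follows Nguyen, Tao and Vu~\cite{NTV}. From random matrix theory we take as input only rigidity, isotropic delocalisation and the overlap bound of~\cite{CEH}. They are stated in Section~\ref{sec:apriori}.

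\subsection*{Notation and conventions}
We set $[N]:=\{1,\dots,N\}$ and $\hs A:=(\Tr A^*A)^{1/2}$. The scalar product is antilinear in its first argument, and $\be_a$ are the coordinate vectors. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$, and $a\sim b$ if also $b\lesssim a$. An event has \emph{very high probability} if, for every $D$, its complement has probability at most $N^{-D}$ for large $N$.

\section{Main results}

Let $W=W^*$ be an $N\times N$ random matrix over $\F=\R$ ($\beta=1$) or $\F=\mathbb C$ ($\beta=2$). Our hypothesis on $W$ is that of~\cite{CES2}.

\begin{assumption}\label{ass}
The entries $w_{ab}$, $a\le b$, are independent. For $a<b$ they have the law of $N^{-1/2}\chi_{\mathrm{od}}$, and for $a=b$ that of $N^{-1/2}\chi_{\mathrm d}$. Both variables are centred, $\E|\chi_{\mathrm{od}}|^2=1$, and $\E\chi_{\mathrm{od}}^2=0$ if $\beta=2$. For every $p$ we have $\E|\chi_{\mathrm{od}}|^p+\E|\chi_{\mathrm d}|^p\le C_p$.
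\end{assumption}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues and $\bu_i\in\F^N$ orthonormal eigenvectors. We multiply the $\bu_i$ by independent uniform phases (signs if $\beta=1$), which does not affect~\eqref{eq:X}. Put $\bx_i:=\sqrt N\bu_i$. Let $\bg_i$ be independent standard Gaussian vectors in $\F^N$, with $\E|\bg_i(a)|^2=1$.

An \emph{observable} on a set $I\subset[N]$ is a deterministic real function
\begin{equation}\label{eq:Q}
Q(\bx)=\sum_{i,j\in I}\br{\bx_i,A_{ij}\bx_j}+\Re\sum_{i\in I}\br{\bq_i,\bx_i},
\end{equation}
where the $A_{ij}=A_{ji}^*\in\F^{N\times N}$ are traceless and $\bq_i\in\F^N$. We set $\|Q\|:=\sum_{i,j}\hs{A_{ij}}+\sum_i\|\bq_i\|$.

\begin{theorem}[Joint law of overlaps]\label{thm:joint}
Let $W$ satisfy Assumption~\ref{ass}, and fix $k\in\mathbb N$ and $\epsilon>0$. For every $I\subset[N]$ with $|I|=k$ and every observable $Q$ on $I$,
\begin{equation}\label{eq:joint}
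\big|\E e^{\ii Q(\bx)}-\E e^{\ii Q(\bg)}\big|\le CN^{-1/2+\epsilon}(1+\|Q\|)^7 .
\end{equation}
Moreover, let $\theta\colon\R^m\to\R$ be a fixed smooth function whose derivatives of all orders grow at most polynomially. If $\|Q_1\|,\dots,\|Q_m\|\le1$, then
\begin{equation}\label{eq:theta}
\big|\E\theta(Q_1(\bx),\dots,Q_m(\bx))-\E\theta(Q_1(\bg),\dots,Q_m(\bg))\big|\le C_\theta N^{-1/2+\epsilon}.
\end{equation}
The constants depend only on $k,\epsilon$, the $C_p$ and, in~\eqref{eq:theta}, on $\theta$.
\end{theorem}

\begin{theorem}[Berry--Esseen bound in QUE]\label{thm:BE}
Let $W$ satisfy Assumption~\ref{ass}, let $i\in[N]$, and let $A=A^*\in\F^{N\times N}$ be deterministic with $\mathring A\ne0$. Let $\mathcal N$ be a standard real Gaussian variable.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every $\epsilon>0$ there is a constant $C$, depending only on $\epsilon$ and the $C_p$, such that
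\begin{equation}\label{eq:BE}
\sup_{s\in\R}\big|\Prob(\cX_i\le s)-\Prob(\mathcal N\le s)\big|\le C\Big(\frac{\Tr|\mathring A|^3}{\hs{\mathring A}^3}+N^{-1/2+\epsilon}\Big).
\end{equation}
\item For any sequences $i=i_N$ and $A=A_N$, the variable $\cX_i$ converges in law to $\mathcal N$ if and only if $\|\mathring A\|/\hs{\mathring A}\to0$. In that case all moments converge as well.
\end{enumerate}
\end{theorem}

\begin{remark}
For the observables of~\cite{CES2} we have $\|\mathring A\|/\hs{\mathring A}\lesssim N^{-1/2}$, so~\eqref{eq:BE} is $O(N^{-1/2+\epsilon})$. By~\eqref{eq:theta} every moment converges at this rate too. Appendix~\ref{app} shows that the exponent $1/2$ cannot be improved in either theorem. When $\|\mathring A\|\sim\hs{\mathring A}$ the law is not asymptotically Gaussian, and we obtain the optimal rate only for smooth test functions.
\end{remark}

\section{The Stein equation}\label{sec:stein}

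In this section we state two propositions and deduce the theorems from them. Fix $I$ and a small $\epsilon>0$. Let $L:=N^\xi$, where $\xi\in(0,\epsilon)$ is chosen last. We write
\[
a\preceq b\qquad\text{if}\quad |a|\le CL^{C'}b\quad\text{for large $N$, with $C'$ independent of $\xi$.}
\]
The constants may depend on $|I|$, on $\epsilon$ and on the orders of derivatives and expansions. Logarithms are absorbed in this notation. An error is \emph{negligible} if it is $\preceq N^{-D}$ for any prescribed $D$, once all expansions are taken to a sufficiently high fixed order.

Let $\gamma_j$ be the $j/N$-quantile of the semicircle law and $\Delta_j:=N^{-2/3}\min(j,N+1-j)^{-1/3}$. Let $\mathcal H$ be the real vector space of self-adjoint matrices over $\F$. Define $\Omega$ as the set of $H\in\mathcal H$ such that
\begin{equation}\label{eq:Omega}
|\lambda_j-\gamma_j|\le L\Delta_j,\qquad |\br{\bu,A\bu'}|\le \frac{L\hs A}{N},\qquad |\br{\bq,\bu}|\le \frac{L\|\bq\|}{\sqrt N}
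\end{equation}
for all $j$ and all unit eigenvectors $\bu,\bu'$ of $H$. Here $A$ and $\bq$ range over deterministic families of at most $N^3$ traceless matrices and vectors. We always include the coordinate vectors, and the traceless matrices and vectors that occur in the expression at hand.

A \emph{sign modification} of $W$ is obtained by changing the signs of a deterministic set of off-diagonal entries in one row, and of their mirror images. The set may be empty. Define the rescaled gap
\[
\gap:=N\min_{i\in I}\min_{j\ne i}|\lambda_i-\lambda_j| .
\]
The following lemma is proved in Section~\ref{sec:apriori}.

\begin{lemma}\label{lem:apriori}
(a) Let $W'$ be a sign modification of $W$. With very high probability, $\Omega$ contains $W'$ and every matrix obtained from $W'$ by multiplying one entry and its mirror image by a number in $[0,1]$.

(b) For the matrix $W$ we have $\Prob(\gap\le\delta)\preceq\delta$ for all $\delta\ge N^{-1/2}$.
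\end{lemma}

Fix a smooth even function $\psi$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $0<\delta\le1$ define
\begin{equation}\label{eq:cutoffs}
\zeta_\delta:=\prod_{i\in I}\psi\Big(\Tr\psi\Big(\frac{N(H-\lambda_i)}{\delta}\Big)\Big),\qquad f(x):=1-\prod_{i\in I}\Big(1-\psi\Big(\frac{x-\gamma_i}{L^2\Delta_i}\Big)\Big).
\end{equation}
The cutoff $\zeta_\delta$ is smooth on $\mathcal H$ and nonincreasing in $\delta$. It vanishes if $\gap\le\delta$ and equals $1$ if $\gap\ge2\delta$. We write $\dv_i$ for the real divergence in the variable $\bx_i\in\F^N=\R^{\beta N}$.

\begin{proposition}[Stein equation]\label{prop:stein}
Let $Q$ be an observable with $T:=1+\|Q\|\le\delta N^{1/2-\epsilon}$, where $\delta\le1$. Let $i,j\in I$, $\vartheta\in\R$, and
\[
\bv(\bx):=\cos(Q(\bx)+\vartheta)\,(A\bx_j+\bq),
\]
where $A\in\F^{N\times N}$ is traceless, $\bq\in\F^N$ and $\hs A+\|\bq\|\le1$. Then
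\[
\E\,\zeta_\delta\big[\dv_i\bv-\beta\Re\br{\bx_i,\bv}\big]\preceq N^{-1/2}T^6 .
\]
\end{proposition}

\begin{proposition}[High frequencies]\label{prop:high}
Let $I=\{i\}$, and let $A=A^*\in\F^{N\times N}$ be traceless with $\hs A=1$. Put
\[
X:=\br{\bx_i,A\bx_i},\qquad\Gamma:=2\sum_{j\ne i}f(\lambda_j)|\br{\bx_j,A\bx_i}|^2 .
\]
If $\delta\le1$ and $N^\epsilon\le|t|\le\delta N^{1/2-\epsilon}-1$, then $\E\,\zeta_\delta\,(1-\psi(L\Gamma))\,e^{\ii tX}\preceq N^{-1}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
We first show that
\begin{equation}\label{eq:cutchar}
\E\zeta_\delta e^{\ii Q(\bx)}-\E\zeta_\delta\,\E e^{\ii Q(\bg)}\preceq N^{-1/2}T^7\qquad\text{if } T\le\delta N^{1/2-2\epsilon},\ \delta\le1 .
\end{equation}
It suffices to treat $\Theta:=\cos(Q+\vartheta)$ in place of $e^{\ii Q}$. Let $\mathcal L:=\sum_{i\in I}(\dv_i\nabla_i-\beta\Re\br{\bx_i,\nabla_i})$ be the Ornstein--Uhlenbeck generator. Mehler's formula gives
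\[
\Theta(\bx)-\E\Theta(\bg)=-\int_0^\infty\E_{\bg}\,\mathcal L\Theta_{s,\bg}(\bx)\,\dd s,\qquad\Theta_{s,\bg}(\bx):=\Theta\big(e^{-\beta s}\bx+\sqrt{1-e^{-2\beta s}}\,\bg\big).
\]
For fixed $s$ and $\bg$ we have $\Theta_{s,\bg}=\cos(Q'+\vartheta')$, where $Q'$ is an observable and
\[
\|Q'\|\le e^{-\beta s}\Big(\|Q\|+2\sum_{i,j}\|A_{ij}\bg_j\|\Big).
\]
With very high probability in $\bg$, this is at most $e^{-\beta s}L\|Q\|$. On the exceptional event we use the trivial bound $|\mathcal L\Theta_{s,\bg}|\le N^Ce^{-\beta s}(1+\|\bg\|)^2$. Otherwise $\nabla_i\Theta_{s,\bg}$ is a linear combination of fields as in Proposition~\ref{prop:stein}, with coefficients of total size $\lesssim\|Q'\|$. Hence $\E_W\zeta_\delta\mathcal L\Theta_{s,\bg}\preceq e^{-\beta s}N^{-1/2}T^7$. Integrating over $s$ proves~\eqref{eq:cutchar}.

Now take $\delta=TN^{-1/2+2\epsilon}$. We may assume $\delta\le1$, since otherwise~\eqref{eq:joint} is trivial with $2\epsilon$ in place of $\epsilon$. Lemma~\ref{lem:apriori}(b) gives $\E(1-\zeta_\delta)\preceq\delta$. Choosing $\xi$ small and renaming $\epsilon$, we obtain~\eqref{eq:joint}.

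With very high probability, $Q_r(\bx)\preceq1$ and $Q_r(\bg)\preceq1$, and all their moments are polynomially bounded. So in~\eqref{eq:theta} we may cut $\theta$ off smoothly at distance $L^C$ from the origin. Then $\int|\widehat\theta(t)|(1+|t|)^7\dd t\preceq1$, and~\eqref{eq:theta} follows from~\eqref{eq:joint} by Fourier inversion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BE}]
We may assume that $A$ is traceless with $\hs A=1$, so that $\cX_i=\sqrt{\beta/2}\,X$. Let $a_j$ be the eigenvalues of $A$, and put $X_g:=\br{\bg_i,A\bg_i}$ and $\varphi(t):=\E e^{\ii tX_g}$. Then
\begin{equation}\label{eq:phi}
|\varphi(t)|=\prod_j\big(1+4t^2a_j^2/\beta^2\big)^{-\beta/4}.
\end{equation}
The variable $X_g$ has the law of a sum of independent centred variables $a_j(|\bg_i(j)|^2-1)$. By the classical Berry--Esseen theorem, $\sqrt{\beta/2}\,X_g$ is within Kolmogorov distance $C\Tr|A|^3$ of $\mathcal N$. It therefore suffices to compare $X$ with $X_g$.

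Let $\rho:=\lceil4/\xi\rceil$. If $\|A\|^2>1/\rho$, then $\Tr|A|^3\ge\rho^{-3/2}$ and~\eqref{eq:BE} is trivial. Assume $\|A\|^2\le1/\rho$. Concavity of the logarithm gives
\begin{equation}\label{eq:concave}
\prod_j(1+sa_j^2)\ge(1+s/\rho)^\rho,\qquad s\ge0 .
\end{equation}
Thus $|\varphi(t)|\le(1+t^2/\rho)^{-\rho/4}$. In particular $X_g$ has a bounded density, and $|\varphi(t)|\lesssim N^{-1}$ for $|t|\ge N^\epsilon$.

Next we show that
\begin{equation}\label{eq:nondeg}
\Prob(\Gamma\le2/L)\preceq N^{-1/2+\epsilon}.
\end{equation}
Choose a set $J$ of $\rho$ indices $j$ with $1\le|j-i|\le\rho$, and let $\Sigma(\bx):=\sum_{j\in J}(\Re\br{\bx_j,A\bx_i})^2$. On $\Omega$ we have $f(\lambda_j)=1$ for $j\in J$, so $\Gamma\ge2\Sigma(\bx)$. The function $e^{-L\Sigma}$ is the mean of $\exp(\ii\sum_jt_j\Re\br{\bx_j,A\bx_i})$ over independent centred Gaussians $t_j$ of variance $2L$. By~\eqref{eq:joint},
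\[
\Prob(\Sigma(\bx)\le1/L)\lesssim\E e^{-L\Sigma(\bx)}\lesssim\E e^{-L\Sigma(\bg)}+L^{7/2}N^{-1/2+\epsilon}.
\]
Conditioning on $\bg_i$ and using~\eqref{eq:concave}, we get
\[
\E e^{-L\Sigma(\bg)}\le\E\big(1+L\|A\bg_i\|^2\big)^{-\rho/2}\le L^{-\rho/4}+e\,\E e^{-\sqrt L\|A\bg_i\|^2}\lesssim L^{-\rho/4}\le N^{-1}.
\]
This proves~\eqref{eq:nondeg}.

We now decompose according to the size of the gap. Let $\delta$ range over the numbers $2^{-n}\in[N^{-1/2+4\epsilon},1]$. Put $\pi_1:=\zeta_1$, and $\pi_\delta:=\zeta_\delta-\zeta_{2\delta}\ge0$ for $\delta<1$. Lemma~\ref{lem:apriori}(b) gives
\[
\E\pi_\delta\preceq\delta,\qquad\E\Big(1-\sum_\delta\pi_\delta\Big)\preceq N^{-1/2+4\epsilon}.
\]
For $|t|\le t_\delta:=\delta N^{1/2-2\epsilon}$ we have
\[
\E\pi_\delta e^{\ii tX}-\varphi(t)\,\E\pi_\delta\preceq\min\big(N^{-1/2+7\epsilon},\,N|t|\big).
\]
The first bound follows from~\eqref{eq:cutchar} if $|t|\le N^\epsilon$, and from Proposition~\ref{prop:high} and~\eqref{eq:nondeg} otherwise. The second follows from $|X|\le N$. Apply Esseen's smoothing inequality~\cite[Ch.~XVI]{Fel} to the law of $X$ weighted by $\pi_\delta$. It yields
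\[
\sup_s\big|\E\pi_\delta\bm1(X\le s)-\Prob(X_g\le s)\,\E\pi_\delta\big|\preceq N^{-1/2+7\epsilon}+\frac{\E\pi_\delta}{t_\delta}\preceq N^{-1/2+7\epsilon}.
\]
Summing over $\delta$, choosing $\xi$ small and renaming $\epsilon$ proves (i).

For (ii), sufficiency follows from (i) and $\Tr|A|^3\le\|A\|$. The moments converge because, by~\eqref{eq:theta}, they are all bounded. Conversely, with $s_j:=4a_j^2/\beta^2$, formula~\eqref{eq:phi} gives
\[
\log|\varphi(1)|+\frac1\beta=\frac\beta4\sum_j\big(s_j-\log(1+s_j)\big)\gtrsim\|A\|^4 .
\]
If $\cX_i$ converges in law to $\mathcal N$, then the left side tends to zero by~\eqref{eq:joint}. Hence $\|A\|\to0$.
\end{proof}

\section{Analysis of the cumulant expansion}\label{sec:analysis}

Throughout this section $N^{-1/2}\le\delta\le1$.

\subsection{Regular functions}
Equip $\mathcal H$ with the scalar product $\Tr HH'$. Let $\sigma$ range over $\{1\}$ if $\beta=1$ and over $\{1,\ii\}$ if $\beta=2$. We use the orthonormal basis $(E_\alpha)$ consisting of the matrices $\be_a\be_a^*$ and $(\sigma\be_a\be_b^*+\bar\sigma\be_b\be_a^*)/\sqrt2$, $a<b$. The \emph{position} of the label $\alpha$ is $\{a,a\}$ or $\{a,b\}$, respectively. For $U\in\mathcal H$ we write $U_\alpha:=\Tr E_\alpha U$, and $\partial_U$ is the derivative in the direction $U$. We abbreviate $\partial_\alpha:=\partial_{E_\alpha}$ and $\partial^\bal:=\partial_{\alpha_1}\cdots\partial_{\alpha_p}$, with $|\bal|=p$. The divergence of a field is $\dv U:=\sum_\alpha\partial_\alpha U_\alpha$.

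We consider functions of $H$ and of the eigenvectors $(\bu_i)_{i\in I}$, defined where $\gap>0$. The eigenvectors are differentiated by the rule
\[
\partial_U\bu_i=S_iU\bu_i,\qquad S_i:=\sum_{j\ne i}\frac{\bu_j\bu_j^*}{\lambda_i-\lambda_j}.
\]
Averaging over the phases of the $\bu_i$ commutes with this rule and produces an ordinary function of $H$. Every expectation includes this average. So inside expectations we may treat our functions as functions of $H$, and the $\partial_\alpha$ commute.

With $f$ from~\eqref{eq:cutoffs}, define
\begin{equation}\label{eq:D}
F:=f(H),\qquad V^\alpha:=FE_\alpha F,\qquad\cD_\alpha:=\partial_{E_\alpha-V^\alpha}=\partial_\alpha-\sum_\mu V^\alpha_\mu\partial_\mu .
\end{equation}
For $H$ in a neighbourhood of $\Omega$ and $i\in I$, we have $f=1$ within distance $3/N$ of $\lambda_i$. First order perturbation theory then gives
\begin{equation}\label{eq:Daction}
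\cD_\alpha\lambda_i=0,\qquad\cD_\alpha\zeta_\delta=0,\qquad\cD_\alpha\bu_i=R_iE_\alpha\bu_i,
\end{equation}
where $R_i:=r(H,\lambda_i)$ and $r(x,\lambda):=(1-f(x))/(\lambda-x)$. Unlike $S_i$, the matrix $R_i$ contains no small denominator.

In the setting of Proposition~\ref{prop:high} we also use the field
\begin{equation}\label{eq:Y}
Y:=[B,H],\qquad B:=N\big(FA\bu_i\bu_i^*-\bu_i\bu_i^*AF\big).
\end{equation}
It preserves the spectrum, and $\partial_Y\bu_i=B\bu_i$ because $\br{\bu_i,B\bu_i}=0$. We call the $\cD_\alpha$, and in that setting also $\partial_Y$, the \emph{tangential} derivatives.

At each $H\in\Omega$ we measure vectors and matrices in an orthonormal eigenbasis of $H$. We write $|\cdot|_p$ for the $\ell^p$ norm of the entries and $|\cdot|_{p\to q}$ for operator norms. The \emph{flat norm} of a matrix is $N|M|_\infty$. By~\eqref{eq:Omega}, $E_\alpha$ has flat norm $\preceq1$, and a matrix $A$ from our family has flat norm $\preceq\hs A$.

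A function $Z$ is \emph{regular of size $s$} in a given norm if, on $\Omega\cap\{\gap\ge\delta\}$,
\[
\big|\partial^\bal\,\mathcal T_1\cdots\mathcal T_mZ\big|\preceq s\,\delta^{-|\bal|}
\]
for all $\bal$ and all tangential derivatives $\mathcal T_1,\dots,\mathcal T_m$, uniformly in the labels. The size is $1$ unless stated otherwise. Regularity is preserved by tangential derivatives, and sizes multiply under bounded multilinear operations. A fixed smooth function with bounded derivatives of a regular scalar is regular.

\begin{lemma}\label{lem:regular}
For $i\in I$ the following functions are regular:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\bu_i$ in the norm $|\cdot|_1$, and the scalars $\lambda_i$, $(\lambda_i-\gamma_i)/\Delta_i$ and $\zeta_\delta$;
\item every $\partial^\bal\phi(H)$ in the norm $|\cdot|_1$, where $\phi(x)$ is $f(x)$, $xf(x)^2$ or, if $I=\{i\}$, $(x-\gamma_i)f(x)/\Delta_i$;
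\item $R_i$ in the norm $|\cdot|_*:=N^{-1}|\cdot|_{\infty\to1}+\Delta_i|\cdot|_{\infty\to2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantiles satisfy $|\gamma_j-\gamma_l|\gtrsim|j-l|^{2/3}\max(\Delta_j,\Delta_l)$. On $\Omega$ the same bound holds for $|\lambda_j-\lambda_l|$ once $|j-l|\ge L^2$. Hence the support of $f$, and every interval of length $1/N$, contain $\preceq1$ eigenvalues. With $z:=\gamma_i+\ii L^2\Delta_i$ we also get, for all $x\in\R$ and $0<\kappa\le1$,
\begin{equation}\label{eq:sums}
\sum_j\frac1{|\lambda_j-x|+\kappa/N}\preceq\frac N\kappa,\qquad\sum_j\frac1{|\lambda_j-z|^2}\preceq\frac1{\Delta_i^2}.
\end{equation}

\emph{Functions of $H$.} Suppose that $\|\phi^{(n)}\|_\infty\preceq(N/\kappa)^n$ for all $n\ge0$. For $x_0\le\dots\le x_m$ the divided differences satisfy
\[
\phi[x_0,\dots,x_m]\preceq\prod_{n=1}^m(x_n-x_{n-1}+\kappa/N)^{-1}.
\]
If $x_m-x_0\le\kappa/N$, this is the mean value theorem. Otherwise it follows by induction from the recursive definition. By the Daleckii--Krein formula~\cite{ST}, the $(j_0,j_m)$ entry of the differential $\dd^m\phi(H)[M_1,\dots,M_m]$ is the sum, over all orderings of the $M_n$, of
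\[
\sum_{j_1,\dots,j_{m-1}}\phi[\lambda_{j_0},\dots,\lambda_{j_m}]\,(M_1)_{j_0j_1}\cdots(M_m)_{j_{m-1}j_m}.
\]
For each ordering of the nodes, fix one node and sum over the others by~\eqref{eq:sums}, starting from the two ends of the chain. If the $M_n$ have flat norm at most $1$, this gives
\begin{equation}\label{eq:DK}
\big|\dd^m\phi(H)[M_1,\dots,M_m]\big|_{\infty\to\infty}\preceq\kappa^{-m}.
\end{equation}
If the support of $\phi$ contains $\preceq1$ eigenvalues, then~\eqref{eq:DK} also holds in $|\cdot|_1$, because one of the nodes must lie in that support. This applies with $\kappa=1$ to the functions in (b).

For $|\lambda-\gamma_i|\le L^2\Delta_i/2$ write $r(H,\lambda)=G\,\widetilde r(H,\lambda)$, where $G:=(H-z)^{-1}$ and $\widetilde r(x,\lambda):=(x-z)r(x,\lambda)$. The partial derivatives of $\widetilde r$ of order $n\ge0$ are $\lesssim N^n$, so~\eqref{eq:DK} applies to $N^{-b}\partial_\lambda^b\widetilde r$ with $\kappa=1$. By~\eqref{eq:sums} we have $|G|_*\preceq1$ and $|M_nG|_{\infty\to\infty}\preceq1$. Therefore
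\begin{equation}\label{eq:rbound}
\big|\partial_\lambda^b\,\dd^m_Hr(H,\lambda)[M_1,\dots,M_m]\big|_*\preceq N^b .
\end{equation}

\emph{Ordinary derivatives.} On $\Omega\cap\{\gap\ge\delta\}$ we have $|S_i|_1\preceq N/\delta$. With $P_i:=\bu_i\bu_i^*$,
\[
\partial_\alpha\lambda_i=\br{\bu_i,E_\alpha\bu_i},\qquad\partial_\alpha S_i=S_i(E_\alpha-\partial_\alpha\lambda_i)S_i-S_i^2E_\alpha P_i-P_iE_\alpha S_i^2 .
\]
We use $|MM'|_1\le|M|_1|M'|_1$ and $|ME_\alpha M'|_1\preceq N^{-1}|M|_1|M'|_1$. Induction on $p=|\bal|\ge1$ gives
\[
|\partial^\bal\bu_i|_1\preceq\delta^{-p},\qquad|\partial^\bal S_i|_1\preceq N\delta^{-p-1},\qquad N\partial^\bal\lambda_i\preceq\delta^{1-p}.
\]
Regard $\dd^m\phi(H)$, for $\phi$ in (b), and $\dd_H^mr(H,\lambda_i)$ as multilinear maps. Their arguments carry the flat norm, and their values carry $|\cdot|_1$ and $|\cdot|_*$, respectively. Call these maps, together with the functions in (a), the \emph{generators}. By the chain rule,~\eqref{eq:DK} and~\eqref{eq:rbound}, applying $\partial^\bal$ to a generator gives $\preceq\delta^{-p}$ in the relevant norm. For $\zeta_\delta$ we use here~\eqref{eq:DK} in $|\cdot|_1$, with $\kappa=\delta$.

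\emph{Tangential derivatives.} By the Leibniz rule, it remains to check that a tangential derivative of a generator is a bounded multilinear expression in generators and constant matrices of flat norm $\preceq1$. The scalars in (a) are annihilated. For $\cD_\alpha\bu_i$ use~\eqref{eq:Daction} and $|R_iE_\alpha\bu_i|_1\le|R_i|_{\infty\to1}|E_\alpha|_\infty|\bu_i|_1$. On either kind of multilinear map, $\cD_\alpha$ raises $m$ by one and inserts the argument $E_\alpha-FE_\alpha F$, and $|FE_\alpha F|_\infty\le|F|_1^2|E_\alpha|_\infty$.

Finally, $B$ is a bounded multilinear expression in $|\cdot|_1$, since $|B|_1\le2N|A|_\infty|F|_1|\bu_i|_1^2$. We have $\partial_Y\bu_i=B\bu_i$. Either kind of map $\mathcal M$ is covariant under conjugation, so
\[
(\partial_Y\mathcal M)[M_1,\dots,M_m]=\big[B,\mathcal M[M_1,\dots,M_m]\big]-\sum_n\mathcal M\big[\dots,[B,M_n],\dots\big].
\]
Taking the commutator with $B$ costs at most a factor $2|B|_1$ in each of our matrix norms.
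\end{proof}

By (a), $\br{\bx_i,A\bx_j}$ and $\br{\bq,\bx_i}$ are regular of sizes $\hs A$ and $\|\bq\|$. Thus an observable $Q$ is regular of size $\|Q\|$. We need two more notions.

A scalar function of $H$ is \emph{tame} if all its derivatives $\partial^\bal$, including the function itself, are regular. Products and derivatives of tame functions are tame. By (b),
\begin{equation}\label{eq:tame}
N^2V^\alpha_\mu=N^2\Tr(E_\mu FE_\alpha F)\quad\text{and}\quad N\Tr(HV^\alpha)=N\Tr(E_\alpha HF^2)\quad\text{are tame.}
\end{equation}

An \emph{amplitude} of size $s$ is a scalar function that is regular of size $s$ and vanishes where $\gap<\delta$. Its phase average is smooth on all of $\mathcal H$. Every derivative of every amplitude below is bounded on $\mathcal H$ by $sN^C(1+\|H\|)^C$. So by Lemma~\ref{lem:apriori}(a), the complement of $\Omega$ contributes negligibly to all expectations.

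\subsection{Removing the singular derivatives}
In this subsection $Z$ is an amplitude of size one, $Q$ is an observable that is regular of size $T$, and $1\le T\le\delta N^{1/2-\epsilon}$. Amplitudes of other sizes are covered by linearity. Put $\Phi:=Ze^{\ii Q}$. On $\Omega$,
\begin{equation}\label{eq:crude}
\partial^\bal\cD_{\mu_1}\cdots\cD_{\mu_m}\Phi\preceq(T/\delta)^{|\bal|}\,T^m,\qquad T/\delta\le N^{1/2-\epsilon}.
\end{equation}

Let $\Psi$ be a function whose $p$-th derivatives are $\preceq N^{C+(1/2-\epsilon)p}$ on $\Omega$, with $C$ independent of $p$. By~\eqref{eq:crude}, all functions that we expand below are of this kind. Evaluate $\Psi$ at a sign modification of $W$, and Taylor expand in one entry around zero, to order $l_*$. By Lemma~\ref{lem:apriori}(a) the remainder has expectation $\preceq N^{C-\epsilon l_*}$, so it is negligible. The cumulant expansion~\cite{KKP} is exact for polynomials. Hence, up to a negligible error,
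\begin{equation}\label{eq:cum}
\E H_\mu\Psi=\sum_{l=1}^{l_*}N^{-(l+1)/2}\sum_{|\bnu|=l}\kappa_{\mu\bnu}\,\E\partial^\bnu\Psi .
\end{equation}
Here all labels in $\bnu$ have the same position as $\mu$, and the coefficients $\kappa_{\mu\bnu}$ are bounded.

The off-diagonal coordinates $H_\mu$ are uncorrelated and have variance $2/(\beta N)$. Summing~\eqref{eq:cum} over the components of a field $U$, we obtain
\begin{equation}\label{eq:ibp}
\E\dv U=\frac{\beta N}2\E\Tr HU+\kappa_0\sum_{\mu\text{ diagonal}}\E\partial_\mu U_\mu+\sum_{l=2}^{l_*}N^{-(l-1)/2}\sum_{\mu,\,|\bnu|=l}\kappa'_{\mu\bnu}\E\partial^\bnu U_\mu ,
\end{equation}
again up to a negligible error and with bounded coefficients.

The next proposition shows that the powers of $1/\delta$ in~\eqref{eq:crude} disappear in expectation. The symbol $\Av$ denotes an arithmetic mean over auxiliary indices. We call a label that depends on these indices \emph{spread} if it takes each value with frequency $O(N^{-2})$.

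\begin{proposition}\label{prop:remove}
Let $|\bal|=p$, and evaluate all functions at a sign modification of $W$. Up to a negligible error, $\E\partial^\bal\Phi$ is a sum of boundedly many terms
\begin{equation}\label{eq:terms}
N^{-w/2}\Av\E\big[Z'\,\cD_{\mu_1}\cdots\cD_{\mu_m}\Phi\big],\qquad w\ge0,\quad m\le p+w,
\end{equation}
where $Z'$ is tame. If $m=p+w$, then each $\mu_n$ is either spread or one of the labels in $\bal$. In particular,
\begin{equation}\label{eq:smooth}
\E\partial^\bal\Phi\preceq T^p .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Psi:=\cD_{\mu_1}\cdots\cD_{\mu_m}\Phi$. We say that $N^{-w/2}\Av\E[Z'\partial^\bnu\Psi]$, with $Z'$ tame and $|\bnu|=n$, has type $(n,m,w)$. We start from type $(p,0,0)$.

Given a term with $n\ge1$, write $\partial^\bnu=\partial^{\bnu'}\partial_\nu$ and use $\partial_\nu=\cD_\nu+\sum_\mu V^\nu_\mu\partial_\mu$. The first summand gives type $(n-1,m+1,w)$. For the second, consider the field $U:=Z'(\partial^{\bnu'}\Psi)V^\nu$. There are $\sim N^2$ labels $\mu$. By~\eqref{eq:tame} and the Leibniz rule,
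\[
Z'\partial^{\bnu'}\sum_\mu V^\nu_\mu\partial_\mu\Psi-\dv U
\]
contributes only terms of type $(n',m,w)$ with $n'\le n-1$. Now apply~\eqref{eq:ibp} to $U$ and use~\eqref{eq:tame} again. The right side has three parts:
\begin{itemize}[leftmargin=*]
\item the trace has type $(n-1,m,w)$;
\item the diagonal sum has only $N$ summands, and gives types $(n',m,w+2)$ with $n'\le n$;
\item the term of order $l\ge2$ gives types $(n',m,w+l-1)$ with $n'\le n-1+l$.
\end{itemize}

No step increases $n+m-w$, so $n+m\le p+w$ throughout. The diagonal sum strictly decreases $n+m-w$, and it is the only source of new labels that are not spread. By~\eqref{eq:crude}, a term of type $(n,m,w)$ is
\[
\preceq N^{-w/2}N^{(1/2-\epsilon)(p+w)}\le N^{p/2-\epsilon w}.
\]
It is therefore negligible once $w$ is large. Each step either increases $w$, or keeps $w$ and decreases $n$. After boundedly many steps, only negligible terms and terms with $n=0$ remain. This proves~\eqref{eq:terms}. By~\eqref{eq:crude} each such term is $\preceq N^{-w/2}T^{p+w}\le T^p$.
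\end{proof}

For $d\in[N]$ let $J_d:=1-2\be_d\be_d^*$.

\begin{lemma}[Parity]\label{lem:parity}
Suppose that the phase average $\Xi$ of $\partial^\bal\Phi$ satisfies $\Xi(J_dHJ_d)=-\Xi(H)$. Then $\E\Xi(W)\preceq N^{-1/2}T^{|\bal|+3}$.
\end{lemma}

\begin{proof}
Let $p=|\bal|$. We have $2\E\Xi(W)=\E\Xi(W)-\E\Xi(J_dWJ_d)$. This telescopes into $N-1$ differences $\E\Xi(W')-\E\Xi(W'')$, where $W'$ and $W''$ are sign modifications that differ in the sign of one entry. Let $W^0$ be the matrix with this entry set to zero. Put $b_n:=N^{-n/2}\max|\E\partial^\bnu\Xi(W^0)|$, the maximum being over $n$ labels at the position of that entry.

Expand $\E\partial^\bnu\Xi(W')$ around $W^0$. Independence and~\eqref{eq:smooth} give, up to a negligible error,
\[
b_n\preceq T^p(T/\sqrt N)^n+\sum_{n<n'\le l_*}b_{n'} .
\]
Downward induction yields $b_n\preceq T^p(T/\sqrt N)^n$. In the expansion of $\E\Xi(W')-\E\Xi(W'')$ around $W^0$, the even orders cancel and the first order has mean zero. So each difference is $\preceq\sum_{n\ge3}b_n\preceq N^{-3/2}T^{p+3}$, up to a negligible error.
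\end{proof}

\subsection{Proof of Proposition~\ref{prop:stein}}
We begin with an exact identity. For $j\ne i$ let $K_{j\sigma}:=\sigma\bu_j\bu_i^*-\bar\sigma\bu_i\bu_j^*$ and $\partial_{j\sigma}:=\partial_{[K_{j\sigma},H]}$. This derivative preserves the spectrum, and $\partial_{j\sigma}\bu_l=K_{j\sigma}\bu_l$ for $l\in I$.

\begin{lemma}\label{lem:div}
Let $\by$ be a smooth $\F^N$-valued function, and let
\[
U:=[\by\bu_i^*-\bu_i\by^*,H]=(\lambda_i-H)\by\bu_i^*+\bu_i\by^*(\lambda_i-H).
\]
Then $\Tr HU=0$ and
\begin{equation}\label{eq:div}
\dv U=\sum_{j\ne i}\sum_\sigma\Re\br{\sigma\bu_j,\partial_{j\sigma}\by}-\beta(N-1)\Re\br{\bu_i,\by}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is cyclicity of the trace. Since $\Tr E[M,E]=0$ for every $M$, any orthonormal basis $(E)$ of $\mathcal H$ gives
\[
\dv U=2\Re\sum_E\Big(\br{\bu_i,[H,E]\partial_E\by}+\br{\partial_E\bu_i,[H,E]\by}\Big).
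\]
Take the basis built like $(E_\alpha)$ from the eigenvectors at the given point. Only the elements $E=(\sigma\bu_j\bu_i^*+\bar\sigma\bu_i\bu_j^*)/\sqrt2$ with $j\ne i$ contribute. For these,
\[
[H,E]=\frac{\lambda_j-\lambda_i}{\sqrt2}K_{j\sigma},\qquad\partial_E=\frac{\partial_{j\sigma}}{\sqrt2(\lambda_i-\lambda_j)},
\]
so the eigenvalue differences cancel. It remains to use $\br{\bu_i,K_{j\sigma}\bw}=-\br{\sigma\bu_j,\bw}$ and $\br{K_{j\sigma}\bu_i,K_{j\sigma}\by}=\br{\bu_i,\by}$.
\end{proof}

\emph{The main term.} Take $\by=N^{-1/2}\zeta_\delta\bv(\bx)$, and let $\dd_l\bv$ be the differential of $\bv$ in $\bx_l$. For $l\ne i$,
\[
\partial_{l\sigma}\by=\zeta_\delta\big(\dd_i\bv[\sigma\bu_l]-\bm1(l\in I)\,\dd_l\bv[\bar\sigma\bu_i]\big).
\]
Moreover, $\dv_i\bv=\sum_{l\in[N]}\sum_\sigma\Re\br{\sigma\bu_l,\dd_i\bv[\sigma\bu_l]}$. On $\Omega$ we have $\br{\bx_i,\bv}\preceq1$, and $\br{\bu_l,\dd_{l'}\bv[\sigma\bu_{l''}]}\preceq T/N$ for $l,l',l''\in I$. So on $\Omega$, formula~\eqref{eq:div} gives
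\[
\dv U-\zeta_\delta\big[\dv_i\bv-\beta\Re\br{\bx_i,\bv}\big]\preceq T/N .
\]
We must therefore show that $\E\dv U\preceq N^{-1/2}T^6$.

\emph{Power counting.} Write $U=N^{-1}(M+M^*)$, where
\[
M:=(\lambda_i-H)\Phi,\qquad\Phi_{cb}:=\zeta_\delta\,\bv(c)\,\overline{\bx_i(b)} .
\]
With $A_{ll'}$ and $\bq_l$ the coefficients of $Q$, define the weights
\[
\omega_c:=N^{-1/2}+\|A^*\be_c\|+|\bq(c)|+\frac1T\Big(\sum_{l,l'\in I}\|A_{ll'}\be_c\|+\sum_{l\in I}|\bq_l(c)|\Big).
\]
Then $\sum_c\omega_c^2\lesssim1$, and so $\sum_c\omega_c\lesssim\sqrt N$. Both $\Phi_{cb}$ and $\lambda_i\Phi_{cb}$ are sums of two functions $Ze^{\pm\ii Q}$ with amplitudes of size $\omega_c$. If $\bnu$ consists of $l$ labels at position $\{a,b\}$, then
\begin{equation}\label{eq:three}
\partial^\bnu M_{ab}=\partial^\bnu(\lambda_i\Phi_{ab})-\sum_cH_{ac}\,\partial^\bnu\Phi_{cb}-\sum_{n=1}^l(E_{\nu_n})_{ab}\,\partial^{\bnu\setminus\nu_n}\Phi_{bb}.
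\end{equation}
Apply~\eqref{eq:smooth} to each term, after expanding $H_{ac}$ by~\eqref{eq:cum} in the middle one. This gives
\begin{equation}\label{eq:naive}
\E\partial^\bnu M_{ab}\preceq T^{l+1}\Big(\omega_a+\frac1N\sum_c\omega_c+\omega_b\Big)\lesssim T^{l+1}(\omega_a+\omega_b).
\end{equation}

We insert this into~\eqref{eq:ibp}, where the trace term vanishes. The diagonal sum is $\preceq N^{-1/2}T^2$. The term of order $l\ge3$ is
\[
\preceq N^{-(l+1)/2}N^{3/2}T^{l+1}\le N^{-1/2}T^4 .
\]
The part of the term $l=2$ with $a=b$ is $\preceq N^{-1}T^3$. It remains to prove that
\begin{equation}\label{eq:third}
\sum_{a\ne b}\max_{|\bnu|=2}\big|\E\partial^\bnu M_{ab}\big|\preceq NT^6,
\end{equation}
where $\bnu$ has position $\{a,b\}$.

\emph{The third cumulant.} Let $d\ne c$. Suppose that $d$ occurs an odd number of times in the list formed by $b$ and the two indices in the position of each label of $\bal$. We claim that
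\begin{equation}\label{eq:odd}
|\E\partial^\bal\Phi_{cb}|+|\E\partial^\bal(\lambda_i\Phi_{cb})|\preceq T^{|\bal|+3}\big(\omega_c\omega_d+|A_{cd}|\big).
\end{equation}

To see this, replace each deterministic matrix $A'$ in $Q$ and $\bv$ by $(A'+J_dA'J_d)/2$, and each deterministic vector $\bq'$ by $(\bq'+J_d\bq')/2$. The matrices remain traceless. The new observable $\widetilde Q$ satisfies $\|Q-\widetilde Q\|\lesssim T\omega_d$, and the $c$-th entry of $A\bx_j+\bq$ changes by $-A_{cd}\bx_j(d)$. We have
\[
e^{\ii Q}-e^{\ii\widetilde Q}=\ii(Q-\widetilde Q)\int_0^1e^{\ii(sQ+(1-s)\widetilde Q)}\dd s .
\]
So by~\eqref{eq:smooth}, the replacement changes the expectations by $\preceq T^{|\bal|+1}(\omega_c\omega_d+|A_{cd}|)$.

Under $H\mapsto J_dHJ_d$ the eigenvectors are multiplied by $J_d$. The eigenvalues, $\widetilde Q$ and the modified $\bv(c)$ are invariant. The factor $\overline{\bx_i(b)}$ and the derivatives together change sign once for each occurrence of $d$ in the list. Lemma~\ref{lem:parity} thus bounds the modified expectations by $N^{-1/2}T^{|\bal|+3}\omega_c\le T^{|\bal|+3}\omega_c\omega_d$. This proves~\eqref{eq:odd}.

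Now take $l=2$ and $a\ne b$ in~\eqref{eq:three}. Apply~\eqref{eq:odd} with $d=b$ to the first term and with $d=a$ to the last. In the middle term with $c\ne b$, first expand $H_{ac}$ by~\eqref{eq:cum}. The new labels have position $\{a,c\}$, which does not contain $b$, so~\eqref{eq:odd} applies with $d=b$. The summand $c=b$ is $\preceq N^{-1}T^3\omega_b$ by~\eqref{eq:cum} and~\eqref{eq:smooth}. Altogether,
\[
\E\partial^\bnu M_{ab}\preceq T^6\Big(\omega_a\omega_b+|A_{ab}|+|A_{ba}|+\frac1N\sum_c\big(\omega_c\omega_b+|A_{cb}|\big)\Big).
\]
Since $\sum_{a,b}(\omega_a\omega_b+|A_{ab}|)\lesssim N$, this proves~\eqref{eq:third} and the proposition.\qed

\subsection{Proof of Proposition~\ref{prop:high}}
The field $Y$ from~\eqref{eq:Y} is that of Lemma~\ref{lem:div} with $\by=NFA\bu_i$. We have $\partial_Y\bu_i=B\bu_i$ and $\partial_{j\sigma}\by=N([K_{j\sigma},F]A+FAK_{j\sigma})\bu_i$. A direct calculation with~\eqref{eq:div} gives
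\[
\partial_YX=\Gamma,\qquad\dv Y=\beta\big(N\Tr FA-X\Tr F\big).
\]
Both functions are regular. By Lemma~\ref{lem:regular}, $(\lambda_i-H)F$ is regular of size $\Delta_i$ in $|\cdot|_1$, and $NA\bu_i$ is regular in $|\cdot|_\infty$. Hence the components $Y_\mu$ are regular of size $\Delta_i/N$.

Near the edge we also need an averaged bound on $\cD_\mu X$. Near $\Omega$ we have $\cD_\mu X=2\Re\br{NR_iA\bu_i,E_\mu\bu_i}$. By Lemma~\ref{lem:regular}(c), the vector $NR_iA\bu_i$ is regular of size $1/\Delta_i$ in $|\cdot|_2$. Bessel's inequality gives $\sum_\mu|\br{\bw,E_\mu\bw'}|^2\le\|\bw\|^2\|\bw'\|^2$. Together with Cauchy--Schwarz, this yields
\begin{equation}\label{eq:edge}
\frac1{N^2}\sum_\mu\big|\partial^\bal\mathcal T_1\cdots\mathcal T_m\cD_\mu X\big|\preceq\frac{\delta^{-|\bal|}}{N\Delta_i}\qquad\text{on }\Omega\cap\{\gap\ge\delta\}.
\end{equation}

Let $Z$ be an amplitude of size one that vanishes where $\Gamma<1/L$. We claim that, up to a negligible error,
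\begin{equation}\label{eq:iterate}
\E Ze^{\ii tX}=N^{-\epsilon}\,\E\widetilde Ze^{\ii tX},
\end{equation}
where $\widetilde Z$ is another such amplitude. Starting from $Z=\zeta_\delta(1-\psi(L\Gamma))$ and applying~\eqref{eq:iterate} $\lceil1/\epsilon\rceil$ times then proves the proposition.

The function $Z/\Gamma$ is an amplitude of size one, because on the support of $Z$ we can write $1/\Gamma$ as $L$ times a fixed smooth function of $L\Gamma$. For the field $U:=(Z/\Gamma)e^{\ii tX}Y$ we have $\Tr HU=0$ and
\[
\dv U=\big(\ii tZ+Z_1\big)e^{\ii tX},\qquad U_\mu=\frac{\Delta_i}NZ_\mu e^{\ii tX},
\]
where $Z_1:=\partial_Y(Z/\Gamma)+(Z/\Gamma)\dv Y$ and the $Z_\mu$ are amplitudes of size one. Apply~\eqref{eq:ibp} and divide by $\ii t$. Then apply Proposition~\ref{prop:remove} with $Q=tX$ to the derivatives of the $U_\mu$. Every resulting term is the expectation of $e^{\ii tX}$ times an amplitude that vanishes where $\Gamma<1/L$. We determine the sizes of these amplitudes.

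The term $Z_1$ has size $1/|t|\le N^{-\epsilon}$, and the diagonal sum has size $\Delta_i\le N^{-2/3}$. Up to bounded coefficients, the remaining terms are
\[
\frac{N\Delta_i}{t\,N^{v/2}}\Av\E\big[Z'\cD_{\mu_1}\cdots\cD_{\mu_m}(Z_\mu e^{\ii tX})\big],\qquad v:=l-1+w\ge1,\quad m\le v+1 .
\]
The mean now includes the labels $\mu,\bnu$ from~\eqref{eq:ibp}, which are spread. Expand the derivatives and sort the result by the power $t^n$ produced by differentiating the exponential.

If $n\le v$, the size is at most
\[
N\Delta_i\,N^{-1/2}\big(|t|/\sqrt N\big)^{v-1}\le N^{-1/6},
\]
because $N\Delta_i\le N^{1/3}$. If $n=v+1$, then $m=l+w$, so $\mu_1$ is spread. Up to a bounded coefficient the amplitude is
\[
\big(t/\sqrt N\big)^v\,N\Delta_i\Av\big[Z'Z_\mu\,(\cD_{\mu_1}X)\cdots(\cD_{\mu_m}X)\big].
\]
Use the Leibniz rule, with~\eqref{eq:edge} for the factor $\cD_{\mu_1}X$ and regularity for the others. This shows that the amplitude has size $(|t|/\sqrt N)^v\le N^{-\epsilon}$, which proves~\eqref{eq:iterate}.\qed

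\section{A priori bounds}\label{sec:apriori}

We write $a\prec b$ if, for every $\tau>0$, we have $|a|\le N^\tau b$ with very high probability, uniformly in all deterministic parameters. We use two known results.

The first is rigidity and isotropic delocalisation~\cite{EYY,BEKYY}; see~\cite{AEK} for a version that allows any diagonal variance. For deterministic $\bq$,
\begin{equation}\label{eq:in1}
|\lambda_j-\gamma_j|\prec\Delta_j,\qquad|\br{\bq,\bu_j}|\prec N^{-1/2}\|\bq\| .
\end{equation}
These bounds do not require identically distributed entries, so they hold for every sign modification of $W$.

The second is~\cite[Theorem 2.2]{CEH}. For the real symmetric or complex Hermitian Wigner matrix $W$ and any deterministic $A$,
\begin{equation}\label{eq:in2}
\max_{j,l}\big|\br{\bu_j,A\bu_l}-\delta_{jl}\br A\big|\prec N^{-1}\hs{\mathring A}.
\end{equation}

As in~\eqref{eq:sums}, rigidity implies $\sum_j\min\{1,(N|\lambda_j-x|)^{-1}\}\prec1$, simultaneously for all $x\in\R$.

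\begin{proof}[Proof of Lemma~\ref{lem:apriori}(a)]
We first extend~\eqref{eq:in2}, for traceless $A$, to a sign modification $W'$ in row $b$. Removing row and column $b$ leaves a Wigner matrix of size $N-1$, up to a scalar factor $1+O(1/N)$. Let $\lambda'_l$ and $\bw_l$ be its eigenvalues and eigenvectors, the latter extended by zero.

Expand an eigenvector of $W'$ with eigenvalue $\lambda$ as $\bu=\bu(b)\be_b+\sum_lc_l\bw_l$. Then
\begin{equation}\label{eq:minor}
(\lambda-\lambda'_l)\,c_l=\br{\bw_l,W'\be_b}\,\bu(b).
\end{equation}
Both factors on the right are $\prec N^{-1/2}$: the first by independence, the second by~\eqref{eq:in1}. Since $|c_l|\le1$, it follows that $\sum_l|c_l|\prec1$. The minor of $A$ has trace $-A_{bb}$. So~\eqref{eq:in1} and~\eqref{eq:in2} for the minor give
\[
\br{\bw_l,A\bw_{l'}}\prec N^{-1}\hs A,\qquad|\br{\be_b,A\bw_l}|+|\br{\bw_l,A\be_b}|\prec N^{-1/2}\hs A .
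\]
Together with $|A_{bb}|\le\hs A$, this proves $\br{\bu,A\bu'}\prec N^{-1}\hs A$ for eigenvectors of $W'$.

Now let $W'+M$ be obtained by rescaling one entry. In the eigenbasis of $W'$ we have $|M|_\infty\prec N^{-3/2}$. Let $\bu$ be any unit eigenvector of $W'+M$, with eigenvalue $\lambda$ and coordinates $c_j$ in that basis. Then
\[
|\lambda-\lambda_j|\,|c_j|\le|M|_\infty|\bu|_1 .
\]
With very high probability, the indices with $|\lambda-\lambda_j|\ge1/N$ contribute at most $|\bu|_1/2$ to $|\bu|_1$. The number of remaining indices is $\prec1$. Hence $|\bu|_1\prec1$, and the eigenvector bounds in~\eqref{eq:Omega} carry over from $W'$ to $W'+M$.

Finally, along the segment from $W'$ to $W'+M$ the eigenvalues are Lipschitz. Almost everywhere their derivatives have the form $\br{\bu,M\bu}\prec N^{-3/2}$. So rigidity carries over too. All these estimates hold on one event for all entries and all rescaling factors.
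\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}(b)]
We follow the interlacing argument of~\cite{NTV}. By a union bound it suffices to treat one gap $\lambda_{i+1}-\lambda_i$.

For each $b$, let $\bw^b$ be the $i$-th eigenvector of $W$ with row and column $b$ removed. Its eigenvalue lies in $[\lambda_i,\lambda_{i+1}]$. So~\eqref{eq:minor} gives
\[
|\br{\bw^b,W\be_b}|\,|\bu_i(b)|\le\lambda_{i+1}-\lambda_i .
\]
On $\Omega$, at least $N/(2L^2)$ indices $b$ satisfy $|\bu_i(b)|^2\ge1/(2N)$. If $\lambda_{i+1}-\lambda_i\le\delta/N$, then each of them satisfies
\begin{equation}\label{eq:smallball}
\big|\sqrt N\Re\br{\bw^b,W\be_b}\big|\le\sqrt2\,\delta .
\end{equation}

Given the minor, $\sqrt N\Re\br{\bw^b,W\be_b}$ is a sum of independent centred variables with total variance $1/\beta$. The sum of their third absolute moments is $\lesssim\max_a|\bw^b(a)|\prec N^{-1/2}$. By the classical Berry--Esseen theorem,~\eqref{eq:smallball} has probability $\preceq\delta+N^{-1/2}$. Markov's inequality for the number of indices $b$ satisfying~\eqref{eq:smallball} completes the proof.
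\end{proof}

\appendix
\section{Optimality of the exponent}\label{app}

For eigenvector projections, the exponent $1/2$ was shown to be optimal in~\cite{BL26}. We give short examples for overlaps, with $\beta=1$.

For Theorem~\ref{thm:joint}, let $\E\chi_{\mathrm{od}}^3\ne0$ and $A:=N^{-1}\sum_{a\ne b}\be_a\be_b^*$. This matrix is traceless and $\hs A\le1$. For $a\ne b$ we have $\E(W^3)_{ab}=N^{-3/2}\E\chi_{\mathrm{od}}^3$. Therefore
\[
\frac1N\sum_i\E\lambda_i^3\br{\bx_i,A\bx_i}=\E\Tr W^3A=(N-1)N^{-3/2}\E\chi_{\mathrm{od}}^3 .
\]
By~\eqref{eq:in1} and~\eqref{eq:in2}, replacing $\lambda_i$ by $\gamma_i$ on the left costs $O(N^{-1+\epsilon})$. Hence $\max_i|\E\br{\bx_i,A\bx_i}|\gtrsim N^{-1/2}$, whereas $\E\br{\bg_i,A\bg_i}=0$.

For Theorem~\ref{thm:BE}, let $W$ be a GOE matrix and $A$ a projection of rank $\lfloor N/3\rfloor$. Then $\bu_i$ is uniform on the sphere, and
\[
\E\br{\bu_i,\mathring A\bu_i}^3=\frac{8\Tr\mathring A^3}{N(N+2)(N+4)},\qquad\text{so}\qquad\E\cX_i^3\sim N^{-1/2}.
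\]
Let $\kappa$ be the left side of~\eqref{eq:BE}. All moments of $\cX_i$ are bounded. Truncating at height $\kappa^{-1/p}$ gives $|\E\cX_i^3|\lesssim\kappa^{1-3/p}$ for every fixed $p>3$. Thus $\kappa\gtrsim N^{-1/2-\epsilon}$ for every $\epsilon>0$.

\end{document}
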